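# Reflectionless limits and rigidity for the 1d cubic NLS with a delta potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing cubic nonlinear Schrödinger equation on the line with a delta potential of either sign, for arbitrary data in $H^1$. We assume no smallness, symmetry, weighted decay, or spectral condition. We prove that every local limit of the solution as $t\to\infty$ is reflectionless on each side of the defect and has purely imaginary spectrum, so it carries neither radiation nor moving solitons. We then prove that a limit has bounded spectrum if and only if it is even, in which case it is a finite standing multi-soliton. We do not exclude non-even limits with unbounded spectrum. They are the only remaining obstruction to soliton resolution near the defect.

## 1. Introduction

This paper concerns the long-time behavior of finite-energy solutions to

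$$
i\partial_t u=Hu-|u|^2u,\qquad u|_{t=0}=u_0\in H^1(\mathbb R),\tag{1.1}
$$

where $H=-\frac12\partial_x^2+q\delta_0$ and $q\neq0$. The equation models an optical soliton meeting a point defect [11]. It has the solitary waves $e^{i\omega t}Q_\omega$, where

$$
Q_\omega(x)=\sqrt{2\omega}\,\operatorname{sech}\Big(\sqrt{2\omega}\,|x|-\operatorname{arctanh}\tfrac{q}{\sqrt{2\omega}}\Big),\qquad \omega>\tfrac12q^2 .
$$

Existing results on such models are either perturbative or restricted by symmetry. Cuccagna and Maeda [4] treat small solitary waves. Masaki, Murphy and Segata [15] prove asymptotic stability of larger ones, for mass-supercritical powers and under a spectral condition. Holmer and Zworski [13] follow a slow soliton of (1.1) over a long but finite time. For even data, (1.1) reduces to an integrable problem on the half-line, which Deift and Park [5] use to compute long-time asymptotics. No integrable structure is known for general data.

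The question behind these works is what an arbitrary solution looks like near the defect after a long time. The expected answer for (1.1) is an even multi-soliton, possibly zero. We prove a part of this statement that holds for all data, and we isolate what is left.

We call $U$ a *limit solution* of $u$ if $u(t_n+t,x)\to U(t,x)$ locally uniformly on $\mathbb R^2$ for some $t_n\to\infty$. Every sequence $t_n\to\infty$ has a subsequence along which such a limit exists, and $U$ solves (1.1).

We describe $U$ through the Zakharov–Shabat system

$$
\partial_x\psi=\begin{bmatrix}-ik&f\\-\bar f&ik\end{bmatrix}\psi,\qquad x>0,\tag{1.2}
$$

with $f(x)=U(t,\pm x)$. For large $\operatorname{Im}k$, the solutions decaying as $x\to\infty$ form a line. The *Weyl function* is $m(k)=\psi_1(0)/\psi_2(0)$ for such a solution. It is meromorphic in the upper half-plane and determines $f$ (Section 2). We write $m_\pm(t,k)$ for the Weyl functions of the two sides.

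**Definition 1.1** (Reflectionless profiles)**.** We say that $f$ is *reflectionless with imaginary spectrum* if there is a holomorphic family $P(k)$, $k\in\mathbb C\setminus i\mathbb R$, of rank-one projections on $\mathbb C^2$ such that

$$
P(\bar k)=P(k)^\dagger,\qquad P(k)\begin{bmatrix}m(k)\\1\end{bmatrix}=0\quad\text{for }\operatorname{Im}k>0 .
$$

The *spectrum* $\Sigma\subset i\mathbb R$ is the set of points near which $P$ has no holomorphic extension.

For orientation, a multi-soliton has a rational $P$, and a pair of poles $k_j,\bar k_j$ corresponds to a soliton of amplitude $2|\operatorname{Im}k_j|$ and velocity $-2\operatorname{Re}k_j$. Radiation appears as a failure of analyticity across the real axis. Conversely, potentials with rational Weyl function are given by the explicit multi-soliton formulas [9].

**Theorem 1.2** (Structure of limit solutions)**.** *Let $q\neq0$ and $u_0\in H^1(\mathbb R)$, and let $U$ be any limit solution of the solution to (1.1). For every $t$, both profiles $U(t,\pm x)$, $x>0$, are reflectionless with imaginary spectrum. Their spectra $\Sigma_\pm$ do not depend on $t$. Moreover, exactly one of the following holds.*

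1. *$U$ is even, and $P_+=P_-$ is rational, with finitely many poles $\pm i\kappa_j$, all satisfying $\kappa_j\ge|q|/2$.*
2. *$U$ is not even, and $\Sigma_+\cup\Sigma_-$ is unbounded.*

The dichotomy rests on a rigidity theorem that applies to all solutions.

**Theorem 1.3** (Rigidity)**.** *Let $q\ne0$ and let $U$ be an $H^1$ solution to (1.1). Suppose there is $R$ such that, for every $t\in\mathbb R$, the functions $m_\pm(t,\cdot)$ extend holomorphically to $\{|k|>R\}$ with $|m_\pm|\le\frac12$. Then $U$ is even or odd.*

The hypothesis holds if $U$ agrees on each half-line with a multi-soliton of the equation without potential. The numbers and velocities of the solitons on the two sides may be unrelated. Thus the even and odd multi-solitons are the only ones that (1.1) admits.

**Corollary 1.4.** *Let $u$ be any $H^1$ solution to (1.1).*

1. *The odd part of $u(t)$ tends to zero locally uniformly as $t\to\infty$ if and only if every limit solution has bounded spectrum. In that case every limit solution is as in Theorem 1.2(1).*
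2. *If $u(t,0)\to0$, then $u(t)\to0$ locally uniformly.*

These results fall short of soliton resolution. They concern the solution near the defect, and they leave the following open.

**Conjecture 1.5.** *The second alternative in Theorem 1.2 does not occur.*

The proof follows the two-step scheme of Komech and Komech [14]: first constrain the spectrum of the limit, then classify the solutions obeying the constraint.

The first step is a non-self-adjoint analogue of Remling's theorem [16], applied to the time half of the Lax pair at the defect. We bound its propagator uniformly in time up to the real $k$-axis, using a subharmonicity argument in the spirit of Domar [8]. The projection $P$ is an iterated limit of propagators, and unitarity makes it Hermitian for real $k$. This gives the conclusion along every sequence of times, with no averaging.

In the second step, the Segal–Wilson construction [17] continues the boundary values of $U$ meromorphically in $t$. We show that the jump condition prevents a certain product of boundary values from having poles. Nevanlinna theory then forces that product to vanish. Complex singularities were used as an obstruction to breathers in perturbative settings by Denzler [6] and by Birnir, McKean and Weinstein [3].

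For large solutions of defocusing equations with a potential, Tao [20] and Soffer and Stewart [19] separate the radiation from a localized or weakly localized remainder, without identifying that remainder. For the cubic equation on the half-line with a forced Robin condition, see [7].

The paper is organized as follows:

- Section 2 introduces the boundary traces, the Lax pair, and the Jost solutions.
- Section 3 proves the uniform estimates for the propagator.
- Section 4 carries out the spectral analysis of limit solutions.
- Section 5 proves Theorem 1.3, and then Theorem 1.2 and Corollary 1.4.
- Appendix A contains two lemmas on subharmonic functions.

## 2. Notation and Preliminaries

We write $A^\dagger$ for the adjoint of a matrix, $e_1,e_2$ for the standard basis of $\mathbb C^2$, and $\sigma_3=\operatorname{diag}(1,-1)$. For a scalar function of a complex variable, $f^*(z)=\overline{f(\bar z)}$. We fix $M=1+\|u_0\|_{L^2}^2$. Implicit constants may depend on $q$ and $\|u_0\|_{H^1}$.

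### 2.1. The Cauchy problem and boundary traces

The domain $D(H)$ consists of the functions in $H^1(\mathbb R)\cap H^2(\mathbb R\setminus\{0\})$ with $f'(0+)-f'(0-)=2qf(0)$. Equation (1.1) is globally well-posed in $H^1$ and preserves $D(H)$ and the condition $xu\in L^2$. Conservation of mass and energy gives $\sup_t\|u(t)\|_{H^1}<\infty$; see [1, 11]. Solutions are unique in $L_t^\infty H^1_x$, by Gronwall's inequality in $L^2$.

Let $w$ be the odd part of $u$, and set

$$
g(t)=u(t,0),\qquad h(t)=\partial_xw(t,0).
$$

The function $w$ solves the free Schrödinger equation with a source bounded in $H^1$. Kato's smoothing estimate and Duhamel's formula therefore define $h$ and give $\sup_s\|h\|_{L^2(s,s+1)}\lesssim1$. By the jump condition, the functions $u(t,\pm x)$, $x>0$, have Dirichlet value $g$ and Neumann values

$$
h_\pm=qg\pm h .
$$

Since $u(t,-x)$ also solves (1.1), statements about the right half-line apply to the left one.

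We say that $u_n\to u$ *locally* if the $u_n$ are solutions bounded in $L_t^\infty H_x^1$ and converge locally uniformly. The limit is then a solution, and $h_n\rightharpoonup h$ in $L^2_{\rm loc}$. To identify this weak limit, test the equation for $w_n$ on $x>0$ against $\varphi(t)\chi(x)$ with $\chi=1$ near $0$. By Arzelà–Ascoli, every sequence of time translates of $u$ has a locally convergent subsequence.

### 2.2. The Lax pair

For $x>0$, equation (1.1) is the compatibility condition of (1.2), with $f=u$, and a linear system in $t$. At $x=0$ the latter reads

$$
\partial_t\psi=T\psi,\qquad T=\begin{bmatrix}A&B\\C&-A\end{bmatrix},\tag{2.1}
$$

where

$$
A=-ik^2+\tfrac i2|g|^2,\qquad B=kg+\tfrac i2h_+,\qquad C=-k\bar g+\tfrac i2\bar h_+ .
$$

When both sides are in play we write $T_\pm$, with $h_\pm$ in place of $h_+$.

Let $\Phi(t,s,k)$ be the propagator of (2.1). It is entire in $k$, has determinant one, and satisfies $\Phi(t,s,\bar k)^\dagger=\Phi(s,t,k)$. In particular it is unitary for real $k$. The Neumann value drops out of $T+T^\dagger$, and

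$$
\|T+T^\dagger\|\le\Lambda(k):=2|\operatorname{Im}k^2|+2|\operatorname{Im}k|\,\|u\|_{L^\infty_{t,x}}.\tag{2.2}
$$

If $u_n\to u$ locally, then $\Phi_n\to\Phi$ locally uniformly. Indeed, the $\Phi_n$ are equicontinuous and one can pass to the limit in the integral equation.

### 2.3. Jost solutions

**Lemma 2.1.** *There is a function $\phi=[b\ \ a]^t$ of $t\in\mathbb R$, $x\ge0$ and $\operatorname{Im}k>0$, holomorphic in $k$, with the following properties. The function $e^{ikx}\phi$ solves (1.2) with $f=u(t)$, the function $e^{ik^2t}\phi(t,0,k)$ solves (2.1), and*

$$
|\phi|\le1,\qquad |a-1|\le\frac{M}{2\operatorname{Im}k},\qquad |b|^2\le\frac{M}{4\operatorname{Im}k}.\tag{2.3}
$$

*If $u_n\to u$ locally, then a subsequence of the $\phi_n$ converges to such a function for $u$.*

*Proof.* For the last claim, apply Montel's theorem at $(t,x)=(0,0)$ and propagate by (2.1) and (1.2). By approximation, we may therefore assume $u_0\in D(H)$ and $xu_0\in L^2$. Then $u(t)\in L^1$, and we solve the Volterra system

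$$
b(x)=-\int_x^\infty e^{2ik(y-x)}ua\,dy,\qquad a(x)=1+\int_x^\infty\bar ub\,dy .
$$

Since $\partial_x|\phi|^2=4\operatorname{Im}k\,|b|^2\ge0$, we have $|\phi|\le1$. Young's inequality gives $\|b\|_{L^2}\le\|u\|_{L^2}/(2\operatorname{Im}k)$, and the other two bounds follow from Cauchy–Schwarz. The time dependence follows from compatibility, because the time matrix tends to $-ik^2\sigma_3$ as $x\to\infty$, uniformly for bounded $t$. ∎

We abbreviate $\phi(t)=\phi(t,0,k)$. Two decaying solutions of (1.2) have zero Wronskian, so the Weyl function is $m=b/a$ at $x=0$. Note that $|a|\ge\frac12$ for $\operatorname{Im}k\ge M$.

The next lemma is of Borg–Marchenko type, and we follow Bennewitz's argument [2].

**Lemma 2.2.** *Two half-line profiles $f,\tilde f$ of $H^1$ solutions with the same Weyl function are equal.*

*Proof.* Let $\Psi,\tilde\Psi$ be the fundamental matrices of (1.2), equal to $I$ at $x=0$. Their norms are at most $e^{|\operatorname{Im}k|x}$. Set $E=\Psi\tilde\Psi^{-1}$, which is entire in $k$.

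For $\operatorname{Im}k\ge M$, multiply both matrices on the right by $\left[\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right]$. This leaves $E$ unchanged and makes the second columns $O(e^{-\operatorname{Im}k\,x})$. Hence $E$ is bounded there. It is bounded for $\operatorname{Im}k\le-M$ because $E(\bar k)^\dagger=E(k)^{-1}$, and it is bounded in the remaining strip for fixed $x$.

So $E$ is independent of $k$. In the differential equation for $E$, the coefficient of $k$ shows that $E$ is diagonal. The diagonal part then gives $E=I$, and the off-diagonal part gives $f=\tilde f$. ∎

## 3. Uniform estimates for the propagator

Define

$$
F(t,s,k)=e^{ik^2(t-s)}\Phi(t,s,k).
$$

**Proposition 3.1.** *Let $\operatorname{Im}k\ge0$, $\operatorname{Re}k\ne0$ and $(t-s)\operatorname{Re}k\ge0$. Then, uniformly in $t$ and $s$,*

$$
\|F(t,s,k)\|\lesssim1+|\operatorname{Re}k|^{-1}\qquad\text{if }\operatorname{Im}k\ge M,\tag{3.1}
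$$

$$
\|F(t,s,k)\|\lesssim_\eta1\qquad\text{if }|\operatorname{Re}k|\ge\eta>0 .\tag{3.2}
$$

*Proof.* We treat $\operatorname{Re}k>0$ and $t\ge s$. The other case is the same with time reversed.

*Step 1: reduction of order.* Let $\operatorname{Im}k>0$, $\nu=\operatorname{Im}k^2>0$ and $N(r)=|\phi(r)|$. Outside a discrete set of $k$, the function $N$ does not vanish.

The solution $\psi(r)=e^{ik^2(r-s)}\phi(r)$ of (2.1) has norm $e^{-\nu(r-s)}N(r)$. Let $\chi$ be any solution with $|\chi(s)|=1$, and write $\chi=c\psi+\chi^\perp$ with $\chi^\perp\perp\psi$. The Wronskian of $\chi$ and $\psi$ is constant and has modulus at most one, so $|\chi^\perp|\le|\psi|^{-1}$. Differentiating $c=\psi^\dagger\chi/|\psi|^2$ gives

$$
c'=\frac{\psi^\dagger(T+T^\dagger)\chi^\perp}{|\psi|^2},\qquad |c'|\le\frac{\Lambda}{|\psi|^{2}} .
$$

Since $|c(s)|\le N(s)^{-1}$, we obtain

$$
\|F(t,s,k)\|\le\frac1{N(t)}+\frac{e^{-2\nu(t-s)}}{N(s)}+\Lambda\int_s^t\frac{e^{-2\nu(t-r)}}{N(r)^2}\,dr.\tag{3.3}
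$$

If $\operatorname{Im}k\ge M$, then $N\ge\frac12$ and $\Lambda/\nu\lesssim1+1/\operatorname{Re}k$. This proves (3.1).

*Step 2: an integral bound near the real axis.* Here $N$ can be very small, since solitons may have eigenvalues near $k$. We work in a fixed rectangle

$$
\mathcal R=\{L^{-1}\le\operatorname{Re}k\le L,\ 0<\operatorname{Im}k\le L\}.
$$

Set

$$
v=\log^+\|F(t,s,\cdot)\|,\qquad v_n=-\log|a(t-n,0,\cdot)|\ge0 .
$$

By (2.2), $|\partial_r\log N|\lesssim1$ on $\mathcal R$. Hence (3.3) gives

$$
\|F\|\lesssim\sum_{n\ge0}e^{-2\nu n+2v_n}\lesssim\nu^{-1}\sup_{n\ge0}e^{2v_n-\nu n}.
$$

For $n\ge1$ we have $2v_n-\nu n\le8v_n^3(\nu n)^{-2}$. Therefore

$$
v\le C+\log^+\frac1\nu+2v_0+\frac8{\nu^2}\sum_{n\ge1}\frac{v_n^3}{n^2}.
$$

Let $\mathcal R_y=\mathcal R\cap\{y\le\operatorname{Im}k\le2y\}$. On $\mathcal R_y$ we have $\nu\gtrsim y$, and Lemma A.2(1) gives $\|v_n\|_{L^3(\mathcal R_y)}\lesssim y^{-1}$. Thus $\int_{\mathcal R_y}v\lesssim y^{-5}$. By Hölder's inequality,

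$$
\int_{\mathcal R_y}v^{1/7}\lesssim y^{-5/7}y^{6/7}=y^{1/7}.
$$

Summing over dyadic $y$ gives $\int_{\mathcal R}v^{1/7}\lesssim_L1$, uniformly in $t$ and $s$.

*Step 3: the pointwise bound.* Since $F$ is unitary for real $k$, the function $v$ vanishes on the real axis. Its extension by zero to the lower half-plane is continuous and subharmonic. Lemma A.1 and Step 2 now bound $F$ uniformly on the segment $\{\operatorname{Re}k=\eta,\ 0\le\operatorname{Im}k\le M\}$.

We thus have a uniform bound on the whole boundary of the half-strip $\{\operatorname{Re}k\ge\eta,\ 0\le\operatorname{Im}k\le M\}$. For fixed $t,s$, the function $F$ is entire of order at most two, by (2.2). The Phragmén–Lindelöf principle extends the bound to the half-strip. Together with (3.1), this proves (3.2). ∎

## 4. Spectral analysis

In this section $U$ is a limit solution of $u$, obtained along $t_n\to\infty$. We denote its propagator by $\Phi_U$ and work on the right half-line.

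### 4.1. Construction of the projection

**Proposition 4.1.** *For every $t$, the profile $U(t)$ is reflectionless with imaginary spectrum, and*

$$
P(t,k)=\Phi_U(t,0,k)P(0,k)\Phi_U(0,t,k).\tag{4.1}
$$

*For all $t,s\in\mathbb R$ and $k\notin i\mathbb R$,*

$$
\|\Phi_U(t,s,k)P(s,k)\|\le C(k)\,|e^{-ik^2(t-s)}|,\tag{4.2}
$$

*where $C(k)\lesssim_\eta1$ for $|\operatorname{Re}k|\ge\eta$, and $C(k)\lesssim1+|\operatorname{Re}k|^{-1}$ for $|\operatorname{Im}k|\ge M$.*

*Proof.* For real $k$, the matrices $W_n=F(t_n,0,k)$ are unitary, and

$$
F(t_n,t_l,k)=W_nW_l^\dagger .
$$

Passing to a subsequence, we may assume that $W_n\to W$ weak-$*$ in $L^\infty(\mathbb R)$. We may also assume that $\phi(t_n+\cdot)$ converges to a Jost solution $\phi_U$ of $U$.

Define

$$
P(k)=\begin{cases}\lim_{l\to\infty}\lim_{n\to\infty}F(t_n,t_l,k),&\operatorname{Re}k>0,\ \operatorname{Im}k>0,\\[2pt]
\lim_{n\to\infty}\lim_{l\to\infty}F(t_n,t_l,k),&\operatorname{Re}k<0,\ \operatorname{Im}k>0.\end{cases}
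$$

These limits exist. Indeed, by (3.2) the functions involved are bounded in $H^\infty$ of each region $\{\pm\operatorname{Re}k>\eta,\ \operatorname{Im}k>0\}$, and their boundary values on the real axis converge weak-$*$. Those boundary values determine every subsequential limit.

In both quadrants, $P$ has boundary values $WW^\dagger$, which are Hermitian. By Morera's theorem, the rule $P(\bar k)=P(k)^\dagger$ extends $P$ holomorphically to $\mathbb C\setminus i\mathbb R$.

For $\operatorname{Im}k>0$ and $\xi\in\mathbb C^2$, Lemma 2.1 and $\det\Phi=1$ give

$$
F(t_n,t_l)\phi(t_l)=e^{2ik^2(t_n-t_l)}\phi(t_n),
$$

$$
\det\big[F(t_n,t_l)\xi,\ \phi(t_n)\big]=\det\big[\xi,\ \phi(t_l)\big].
$$

The exponential tends to zero in the inner limit. Hence

$$
P\phi_U(0)=0,\qquad \det[P\xi-\xi,\ \phi_U(0)]=0 .
$$

Outside a discrete set of $k$ we have $\phi_U(0)\ne0$, and these identities say that $P$ is a rank-one projection with kernel spanned by $\phi_U(0)$. By analyticity, $P^2=P$ and $\operatorname{tr}P=1$ everywhere. This proves the claim at $t=0$, and (4.1) defines a projection with the required properties at time $t$.

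Finally, in the two upper quadrants, $e^{ik^2(t-s)}\Phi_U(t,s)P(s)$ is the same iterated limit of $F(t_n+t,t_l+s)$. So (4.2) follows there from Proposition 3.1. Taking adjoints gives it in the lower half-plane. ∎

The entry $P_{11}$ does not vanish identically in either of the half-planes $\pm\operatorname{Re}k>0$. Otherwise $P=e_2e_2^\dagger$ on the corresponding real half-axis, hence on that half-plane, contradicting $a\not\equiv0$. Therefore $m=-P_{12}/P_{11}$ continues the Weyl function meromorphically to $\mathbb C\setminus i\mathbb R$, and

$$
P=\frac1{1+mm^*}\begin{bmatrix}1&-m\\-m^*&mm^*\end{bmatrix}.\tag{4.3}
$$

By (4.1), the spectrum $\Sigma$ does not depend on $t$.

### 4.2. Limits with Robin or Dirichlet traces

In the next proposition, $g$ and $h$ are the traces of $U$.

**Proposition 4.2.** *If $h\equiv0$, then $P$ is rational and its poles $\pm i\kappa_j$ satisfy $\kappa_j\ge|q|/2$. If $g\equiv0$, then $U\equiv0$.*

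*Proof.* If $h\equiv0$, let $K(k)=\operatorname{diag}(iq-2k,\ iq+2k)$, which is Sklyanin's matrix [18]. If $g\equiv0$, let $K=I$. In both cases a direct computation gives

$$
T(-k)K(k)=K(k)T(k).
$$

For $k^2\notin\mathbb R$, the solutions of (2.1) that are $O(|e^{-ik^2t}|)$ on $\mathbb R$ form at most a line, since any two have zero Wronskian. By (4.2), this line is the range of $P$. Thus $K(k)$ maps the range of $P(k)$ onto that of $P(-k)$. By (4.3), this means

$$
m(-k)=r(k)m(k),\qquad r(k)=\frac{iq-2k}{iq+2k}\quad\text{or}\quad r\equiv1,\ \text{respectively}.\tag{4.4}
$$

Since $m$ is meromorphic in the whole upper half-plane, both $m$ and $P$ are meromorphic on $\mathbb C\setminus\{0\}$.

On the positive imaginary axis, (4.4) gives

$$
m^*(i\kappa)=r(i\kappa)\overline{m(i\kappa)},\qquad 1+mm^*=1+r|m|^2 .
$$

In the Robin case $r(i\kappa)=(q-2\kappa)/(q+2\kappa)$, which is positive for $\kappa<|q|/2$. So $P$ has no poles with $0<|\kappa|<|q|/2$, and it is bounded on the imaginary axis near $0$. By (2.3), it has no poles with $|\kappa|$ large. In the Dirichlet case it has no poles at all and is bounded on the imaginary axis.

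To treat $k=\infty$, apply Lemma A.1 to $\|P\|$ with exponent $\frac12$, on unit discs. Together with (4.2) at $t=s$, this shows that $P$ is bounded for large $|k|$.

It remains to treat $k=0$. By (4.4) and $m=b/a$, the entries of $P$ are quotients of bounded holomorphic functions in the upper half-plane. Hence $\log\|P\|\le C-\log|d|$ there, for some holomorphic $d\not\equiv0$ with $|d|\le1$. Lemma A.2(2) gives

$$
\int_0^\pi\log^+\|P(\varrho e^{i\theta})\|\sin\theta\,d\theta=O(\varrho^{-1})\qquad\text{as }\varrho\to0 .
$$

Consider the part of an upper quadrant with $\varrho<|k|<\varrho_0$, for a small fixed $\varrho_0$. The function $P$ is bounded on the two sides and on the outer arc, uniformly in $\varrho$. Seen from a fixed point, the harmonic measure on the inner arc is $O(\varrho^2)|\sin2\theta|\,d\theta$. Letting $\varrho\to0$ shows that $P$ is bounded near $0$.

Thus $P$ is rational. If $g\equiv0$, it is constant, and (2.3) gives $m\equiv0$. Lemma 2.2, applied on each side, yields $U\equiv0$. ∎

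## 5. Proof of rigidity

Let $U$ be as in Theorem 1.3, with traces $g,h$. The main task is to prove that

$$
X:=\bar gh
$$

vanishes identically. We write $\rho=|g|^2$ and let $\epsilon\in\{+,-\}$ label the side.

### 5.1. Expansion at $k=\infty$

By (2.3), $m_\epsilon(t,\infty)=0$, so we may write $m_\epsilon=\sum_{j\ge1}m_jk^{-j}$. By Vitali's theorem, $m_\epsilon$ is continuous in $t$. The Riccati equation

$$
\partial_tm_\epsilon=B+2Am_\epsilon-Cm_\epsilon^2
$$

holds in integrated form for $\operatorname{Im}k\ge M$, and hence for all $|k|>R$. Comparing powers of $k$ gives

$$
m_1=\frac g{2i},\qquad m_2=\frac{h_\epsilon}4,\qquad 2im_3=-m_1'+i\rho m_1+\bar gm_1^2 .\tag{5.1}
$$

In particular, $h$ is bounded and continuous, and $m_3$ does not depend on $\epsilon$.

Define

$$
\gamma^\epsilon=Cm_\epsilon-\tfrac i2\rho=\sum_{j\ge1}\gamma^\epsilon_jk^{-j}.
$$

The constant term vanishes by (5.1), and

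$$
\gamma_1^+=\tfrac14(\bar X-X),\qquad \gamma_2^+-\gamma_2^-=\tfrac i8\big(|h_+|^2-|h_-|^2\big)=\tfrac{iq}4(X+\bar X).\tag{5.2}
$$

Since $q\ne0$, both $X$ and $\bar X$ are linear combinations of the $\gamma_j^\epsilon$.

Let $\alpha=\exp\int_0^t\gamma^\epsilon\,ds$. For $\operatorname{Im}k\ge M$ we have $\alpha=a(t,0,k)/a(0,0,k)$, so $\log|\alpha|$ is bounded in $t$. The averages $t^{-1}\int_0^t\gamma^\epsilon\,ds$ form a normal family near $k=\infty$. Each of their limit points as $t\to\infty$ vanishes at infinity and has zero real part on an open set, so it is zero. Hence

$$
\lim_{t\to\infty}\frac1t\int_0^tX\,ds=0.\tag{5.3}
$$

With the star acting in the variable $k$, set

$$
\mu(t,k)=\begin{bmatrix}\alpha^*&\alpha m_\epsilon\\-\alpha^*m_\epsilon^*&\alpha\end{bmatrix}.
$$

This matrix is holomorphic and invertible for $|k|>R$ and equals $I$ at infinity. Moreover, $\mu e^{-ik^2t\sigma_3}$ is a fundamental matrix of (2.1).

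### 5.2. Continuation to complex time

**Lemma 5.1.** *For each $|k|>2R$, the function $\mu(\cdot,k)$ extends to a meromorphic function of finite order on $\mathbb C$. So do the Laurent coefficients of $\mu$ at $k=\infty$.*

*Proof.* Let $\Gamma(t,k)=e^{-ik^2t\sigma_3}\mu(0,k)^{-1}$. For real $t$, the product $\mu\Gamma=\Phi(t,0,k)$ is entire in $k$.

Work in $L^2$ of the circle $|k|=2R$. Let $\Pi_-$ be the projection onto negative powers of $k$, and $\Pi_+=I-\Pi_-$. Then $\zeta=\mu-I$ satisfies $\Pi_-(\zeta\Gamma)=-\Pi_-\Gamma$. Multiplying by $\Gamma^{-1}$ and projecting again gives

$$
(I-\mathcal K(t))\zeta=-\Pi_-\big((\Pi_-\Gamma)\Gamma^{-1}\big),\qquad \mathcal K(t)\zeta:=\Pi_-\big(\Pi_+(\zeta\Gamma)\Gamma^{-1}\big).
$$

The operator $\mathcal K(t)$, acting on the range of $\Pi_-$, is entire in $t$. Also $\mathcal K(0)=0$, because $\Gamma(0,\cdot)$ is holomorphic outside the circle, including at infinity.

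On $2R\le|k|\le4R$ we have $\|\Gamma^{\pm1}\|\le e^{C(1+|t|)}$. So the Fourier coefficient of $\Gamma$ of index $j\ge0$ is at most $e^{C(1+|t|)}2^{-j}$. The map $\zeta\mapsto\Pi_+(\zeta\Gamma)$ is a Hankel operator built from these coefficients. Hence the singular values of $\mathcal K(t)$ obey

$$
s_n\le e^{C(1+|t|)-cn}.
$$

Let $\tau=\det(I-\mathcal K)$. Both $|\tau|$ and $\|\tau(I-\mathcal K)^{-1}\|$ are at most $\prod_n(1+s_n)$ [10, Ch. V, §5], and this product is at most $e^{C(1+|t|)^2}$. Thus $\tau$ and $\tau\zeta$ are entire of order at most two, and $\tau(0)=1$. ∎

By (5.1), $g$ and $h$ extend meromorphically with finite order. From now on the star acts in the variable $t$, and

$$
\rho=gg^*,\qquad X=g^*h,\qquad X^*=gh^*,\qquad \rho\,hh^*=XX^* .
$$

The functions $\int_0^t\gamma_j^\epsilon\,ds$ are the Laurent coefficients of $\log\mu_{22}$, so they are meromorphic. By (5.2), $X$ and $X^*$ are derivatives of meromorphic functions. In particular, **neither has a simple pole**.

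Suppose, for a contradiction, that $X\not\equiv0$. We have

$$
B=\tfrac i2\big[(q-2ik)g+\epsilon h\big],\qquad C=\tfrac i2\big[(q+2ik)g^*+\epsilon h^*\big].
$$

Call $k$ *admissible* if $|k|>2R$ and $B\not\equiv0$ for both signs $\epsilon$. This excludes at most two values of $k$ with $|k|>2R$.

The function $y=\mu_{11}e^{-ik^2t}\not\equiv0$ is the first component of a meromorphic solution to (2.1). Eliminating the second component gives

$$
\frac{y''}y-\frac{B'}B\frac{y'}y=A^2+BC+A'-A\frac{B'}B .
$$

Let $\mathcal Q_\epsilon$ denote $-4$ times either side. Expanding the right side, we find

$$
\begin{aligned}
\mathcal Q_\epsilon={}&\rho^2+hh^*+\epsilon\big[(q+2ik)X+(q-2ik)X^*\big]\\
&+q^2\rho-2i\rho'+(2i\rho-4ik^2)\frac{B'}B+4k^4 .
\end{aligned}\tag{5.4}
$$

The left side is built from logarithmic derivatives of meromorphic functions. Therefore:

> **(P)** At every point, $\mathcal Q_\epsilon$ has a pole of order at most two, and the coefficient of the double pole is an integer.

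### 5.3. Absence of poles

**Lemma 5.2.** *The function $X$ is entire.*

*Proof.* If not, it has a pole of order at least two. Since $X^*(t)=\overline{X(\bar t)}$, there is a point $t_0$ at which $X$ has a pole of order $n\ge2$ and $X^*$ has a pole of order at most $n$. Write $z=t-t_0$.

*Case 1: $h/g$ is holomorphic at $t_0$.* Since $X=\rho h/g$, the function $\rho$ has a pole of order $\ell\ge n$. The pole of $hh^*=X^*h/g$ has order at most $n$. In (5.4), the term $\rho^2$ therefore has order $2\ell\ge4$, while every other term has order at most $\ell+1<2\ell$. This contradicts (P).

*Case 2: $h/g$ has a pole at $t_0$.* Now $\rho=Xg/h=O(z^{1-n})$. Also $B'/B=h'/h+O(1)$ for both signs. Subtracting the two versions of (5.4) gives

$$
\mathcal Q_+-\mathcal Q_-=2\big[(q+2ik)X+(q-2ik)X^*\big]+O(z^{1-n}).
$$

Let $c\ne0$ and $\tilde c$ be the coefficients of $z^{-n}$ in $X$ and $X^*$.

If $n\ge3$, then (P) gives $(q+2ik)c+(q-2ik)\tilde c=0$ for all admissible $k$. Since $q\neq0$, this forces $c=0$, a contradiction.

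If $n=2$, then (P) shows that $2[(q+2ik)c+(q-2ik)\tilde c]$ is an integer for all admissible $k$. So $\tilde c=c$, and $XX^*$ has a pole of order four. As $\rho=O(z^{-1})$, the function $hh^*=XX^*/\rho$ has a pole of order at least three. Every other term in (5.4) is $O(z^{-2})$, which again contradicts (P). ∎

### 5.4. Growth at infinity

*Proof of Theorem 1.3.* Fix admissible $k_1\ne k_2$. Let $S(t)$ be $1+|\rho'/\rho|$ plus the sum of

$$
|y'/y|+|y''/y|+|B'/B|
$$

over $k\in\{k_1,k_2\}$ and both signs $\epsilon$.

For a meromorphic $f\not\equiv0$ of finite order, the lemma on the logarithmic derivative [12, Ch. 2–3] states that

$$
\int_0^{2\pi}\log^+|f^{(j)}/f|(re^{i\theta})\,d\theta=O(\log r).
$$

Hence $\int_0^{2\pi}\log S(re^{i\theta})\,d\theta=O(\log r)$.

By (5.4), for each of the four choices of $(k,\epsilon)$,

$$
\Big|\rho^2+hh^*+\epsilon\big[(q+2ik)X+(q-2ik)X^*\big]\Big|\lesssim S^2(1+|\rho|).
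$$

The vectors $(q+2ik_j,\ q-2ik_j)$, $j=1,2$, have determinant $4iq(k_1-k_2)\ne0$. Therefore

$$
|X|+|X^*|+|\rho^2+hh^*|\lesssim S^2(1+|\rho|).
$$

The identity $\rho^3=\rho(\rho^2+hh^*)-XX^*$ now gives $|\rho|^3\lesssim S^4(1+|\rho|)^2$. So $|\rho|\lesssim S^4$ and $|X|\lesssim S^6$.

By Lemma 5.2, $X$ is thus an entire function with Nevanlinna characteristic $O(\log r)$, that is, a polynomial. It is bounded on $\mathbb R$, so it is constant. By (5.3), it is zero. This contradiction shows that $g^*h\equiv0$, and hence $h\equiv0$ or $g\equiv0$.

Suppose $h\equiv0$. Then $T_+=T_-$. For $k$ in the open first quadrant, the two solutions $e^{ik^2t}\phi_\pm(t)$ decay as $t\to+\infty$, so their Wronskian vanishes. Thus $m_+=m_-$, and $U$ is even by Lemma 2.2.

If $g\equiv0$, the same argument applies to $U(t,x)$ and $-U(t,-x)$ and shows that $U$ is odd. ∎

### 5.5. Conclusion

*Proof of Theorem 1.2.* The first two assertions follow from Proposition 4.1, applied on each side. If $U$ is even, then $h\equiv0$, and Proposition 4.2 gives alternative (1). It remains to show that $U$ is even whenever $\Sigma_+\cup\Sigma_-$ is bounded.

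In that case $P_\pm(t,\cdot)$ are holomorphic for large $|k|$. By (4.2) at $t=s$ and Lemma A.1 with exponent $\frac12$, they are bounded there, uniformly in $t$. So they are holomorphic at infinity.

The value $P_\pm(t,\infty)$ is an orthogonal projection, as one sees along the real axis. It annihilates $e_2$, by (2.3). Hence

$$
P_\pm(t,k)=e_1e_1^\dagger+O(|k|^{-1})
$$

uniformly in $t$, and the Weyl functions $-P_{12}/P_{11}$ satisfy the hypothesis of Theorem 1.3. So $U$ is even or odd. If it is odd, it vanishes by Proposition 4.2, and is therefore even. ∎

*Proof of Corollary 1.4.* By compactness, the odd part of $u(t)$ tends to zero locally uniformly exactly when all limit solutions are even. So (1) follows from Theorem 1.2. In (2), every limit solution has $g\equiv0$ and vanishes by Proposition 4.2. ∎

**Remark 5.3.** Boundedness of the spectrum is what allows the global continuation in Lemma 5.1. A proof of Conjecture 1.5 along these lines would have to rule out singularities in complex time other than poles.

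## Appendix A. Two lemmas on subharmonic functions

The first lemma is a classical inequality of Hardy and Littlewood.

**Lemma A.1.** *Let $v\ge0$ be continuous on a closed disc $D$ and subharmonic inside, and let $0<p\le1$. Then*

$$
\sup_{z\in D}\operatorname{dist}(z,\partial D)^2\,v(z)^p\lesssim_p\int_Dv^p .
$$

*Proof.* Let the supremum be positive and attained at $z_0$, at distance $d$ from $\partial D$. On the disc of radius $d/2$ about $z_0$ we have $v^p\le4v(z_0)^p$. The sub-mean value inequality on that disc gives $v(z_0)\lesssim_pd^{-2}v(z_0)^{1-p}\int_Dv^p$. ∎

**Lemma A.2.** *Let $f\not\equiv0$ be holomorphic in the upper half-plane, with $|f|\le1$.*

1. *If $|f(iM)|\ge\frac12$ and $0<y\le L$, then the $L^3$ norm of $\log|f|$ on $\{|\operatorname{Re}k|\le L,\ y\le\operatorname{Im}k\le2y\}$ is at most $C(L,M)\,y^{-1}$.*
2. *As $\varrho\to0$, $\int_0^\pi\big|\log|f(\varrho e^{i\theta})|\big|\sin\theta\,d\theta=O(\varrho^{-1})$.*

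*Proof.* The canonical factorization gives

$$
-\log|f(k)|=\sum_jG(k,k_j)+\int_{\mathbb R}\frac{\operatorname{Im}k}{|k-\xi|^2}\,d\lambda(\xi)+c\operatorname{Im}k,
$$

where $\lambda\ge0$, $c\ge0$, and

$$
G(k,\zeta)=\frac12\log\Big(1+\frac{4\operatorname{Im}k\operatorname{Im}\zeta}{|k-\zeta|^2}\Big).
$$

The quantity

$$
\mathcal M=\sum_j\frac{\operatorname{Im}k_j}{1+|k_j|^2}+\int\frac{d\lambda}{1+\xi^2}+c
$$

is finite, and $\mathcal M\lesssim_M-\log|f(iM)|$.

For (1), the Poisson kernel is $O(y^{-1}(1+\xi^2)^{-1})$ on the given rectangle. If $\operatorname{Im}\zeta\le y/2$ or $|\zeta|\ge10L$, then

$$
G(k,\zeta)\lesssim y^{-1}\frac{\operatorname{Im}\zeta}{1+|\zeta|^2}
$$

there. For the remaining $\zeta$, we have $\|G(\cdot,\zeta)\|_{L^3}\lesssim1\lesssim y^{-1}\operatorname{Im}\zeta$. Minkowski's inequality bounds the norm by $Cy^{-1}\mathcal M$.

For (2), the integrals of the two kernels against $\sin\theta\,d\theta$ are

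$$
\pi\operatorname{Im}\zeta\,\min\{\varrho^{-1},\varrho|\zeta|^{-2}\}\qquad\text{and}\qquad\tfrac\pi2\min\{\varrho^{-1},\varrho\xi^{-2}\}.
$$

The total is therefore $O(\varrho^{-1}\mathcal M)$ for $\varrho\le1$. ∎
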